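\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\def\dd{\,{\rm d}}
\def\eps{\varepsilon}
\def\RR{\mathbb{R}}
\def\one{\mathbf{1}}
\def\bP{\boldsymbol{P}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\te}{\tilde{\mathsf{e}}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sh}{\mathsf{h}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Large solutions of the Boltzmann equation]{Decay and enhanced dissipation for large solutions of the Boltzmann equation on the whole space}
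\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Boltzmann equation on $\RR^3$, with or without angular cutoff, for arbitrary data of finite relative entropy with respect to a global Maxwellian $\mu$. No smallness, regularity or a priori bound is assumed. We prove that weak solutions converge to $\mu$ globally in space: $\sqrt{F(t)}-\sqrt\mu\to0$ in $L^2$ as $t\to\infty$, with a velocity weight in the case of soft potentials. This is a kinetic counterpart of Leray's decay problem. Truncated moments decay algebraically in time average, uniformly in the collision frequency $\nu$, on the time-scale of Taylor dispersion. For kernels with an angular singularity of order $s$ we also determine the weakly collisional limit $\nu\to0$. Uniformly in time, the solution approaches an explicit profile, and asymptotically all of its relative entropy is dissipated on the time-scale $\nu^{-1/(1+2s)}$.
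\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns large solutions of the Boltzmann equation
\begin{equation}\label{eq:B}
\partial_tF+v\cdot\nabla_xF=\nu\cQ(F,F),\qquad F|_{t=0}=F_{in}\ge0,\qquad x,v\in\RR^3,
\end{equation}
with Knudsen number $1/\nu\ge1$. We ask how they behave as $t\to\infty$ and as $\nu\to0$. The collision operator is
\[
\cQ(F,F)=\iint B\,(F'F_*'-FF_*)\dd\sigma\dd v_*,\qquad
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v_*'=v+v_*-v',
\]
with the usual notation $F'=F(v')$, and so on. We take $B=|v-v_*|^\gamma b(\cos\theta)$, where $\theta$ is the angle between $v-v_*$ and $\sigma\in\mathbb S^2$, and $b$ is supported in $\theta\le\pi/2$. We assume
\begin{equation}\label{eq:K}
-3<\gamma\le1,\qquad 0<s<1,\qquad \gamma+2s<2,\qquad C^{-1}\le b(\cos\theta)\le C\theta^{-2-2s}.
\end{equation}
This covers hard spheres ($\gamma=1$, $b$ constant) and the inverse power laws. The gas is in equilibrium at infinity, in the sense that its relative entropy
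\[
H(F)=\iint\Phi(F/\mu)\,\mu\dd x\dd v,\qquad \Phi(y)=y\log y-y+1,\qquad \mu=(2\pi)^{-3/2}e^{-|v|^2/2},
\]
is finite. We write $H_0=H(F_{in})$.

For small smooth perturbations of $\mu$ the picture is rather complete. Global solutions without cutoff were constructed in \cite{GS,AMUXY}, and their decay on $\RR^3$ was found in \cite{Strain}. Bedrossian, Coti Zelati and Dolce \cite{BCD} described the dependence on $\nu$; see \cite{CLN} for the Vlasov--Poisson--Landau system on the torus. They showed that a spatial frequency $k$ is damped by \emph{enhanced dissipation} at times $(\nu|k|^{2s})^{-1/(1+2s)}$ if $|k|\gg\nu$, and by \emph{Taylor dispersion} at times $\nu/|k|^2$ if $|k|\ll\nu$. Data of large amplitude that are small in integral norms are treated, with cutoff, in \cite{DHWY}.

For general data only weak solutions are known to exist \cite{DL,Lions,AV}, and much less is known about their dynamics. Compactness arguments \cite{Des,Lions} give convergence of time translates along subsequences, on bounded sets and without a rate. On $\RR^3$ such local statements do not show that a perturbation decays, since it may just leave every bounded set. The quantitative theorem of Desvillettes and Villani \cite{DV} is set in a bounded region and assumes uniform regularity. This assumption was reduced to macroscopic bounds in \cite{IS} and, with cutoff, to a weighted $L^1_vL^\infty_x$ bound in \cite{HJKLP}. See also \cite{Lee} for a constructive approach at low regularity. For the Navier--Stokes equations on $\RR^3$, the question whether large weak solutions decay in the energy norm was raised by Leray \cite{Leray} and answered in \cite{Kato,Schonbek,Wiegner}. To our knowledge no such result was available for \eqref{eq:B}, and enhanced dissipation had not been established for its large weak solutions.

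Our aim is to prove both. Set $G=F/\mu$ and $[\varphi]=\int\varphi\mu\dd v$, and define
\[
\sd=\frac14\iiint B\mu\mu_*\,j(G'G_*',GG_*)\dd\sigma\dd v_*\dd v,\qquad j(a,b)=(a-b)\log\frac ab,\qquad D(t)=\int\sd\dd x.
\]
If $b$ is integrable on $\mathbb S^2$, a \emph{weak solution} is any renormalized solution with the entropy inequality. That is, $0\le F\in C([0,\infty);L^1_{loc})$, $F(0)=F_{in}$, and
\begin{equation}\label{eq:ren}
\mu(\partial_t+v\cdot\nabla_x)\beta(G)=\nu\dot\beta(G)\cQ(F,F),\qquad H(F(t))+\nu\int_0^tD\le H_0
\end{equation}
for all $t$ and all $\beta\in C^1([0,\infty))$ whose derivative $\dot\beta$ has compact support. Such solutions exist whenever $H_0<\infty$ \cite{Lions}; see also \cite{GSR09}.

If $b$ is not integrable, a weak solution is any limit of such solutions $F_n$ for the kernels $b_n=\min\{b,n\}$, with the same datum, along a sequence $n\to\infty$. The limit is taken almost everywhere, and weakly in $L^1_{loc}$ at each time. These limits exist and are renormalized solutions with defect measure, by the theory of Alexandre and Villani \cite{AV}; see \cite{Arsenio} for the setting of finite relative entropy.

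Fix a nondecreasing $\beta_1\in C^2$ that equals $y-1$ on $[0,2]$ and is constant on $[3,\infty)$. As in \cite{BGL}, we use a truncated fluctuation $h=\beta_1(G)$, so that $|h|\approx\min\{1,|F/\mu-1|\}$. We write $f_{>k}$ for the restriction of $f$ to spatial frequencies $|\xi|>k$, and $f_{\le k}=f-f_{>k}$.

\begin{theorem}\label{thm:decay}
Assume \eqref{eq:K} and $H_0<\infty$, and let $F$ be a weak solution of \eqref{eq:B}.

\smallskip\noindent{\rm(i)} With $\varpi=\jap v^{\min\{\gamma,0\}}$,
\[
\cH(t):=\iint\big(\sqrt{F(t)}-\sqrt\mu\big)^2\varpi\dd x\dd v\longrightarrow0\qquad\text{as }t\to\infty.
\]

\noindent{\rm(ii)} For every polynomial $p(v)$ and all $k>0$, $T\ge1$,
\[
\frac1T\int_0^T\norm{[hp]_{>k}}_{L^2_x}^2\dd t\lesssim\Big(\frac{\nu}{k^2T}\Big)^{\frac1{14}}+\Big(\frac1{kT}\Big)^{\frac17},\qquad
\frac1T\int_0^T\norm{[h^2]}_{L^2_x}^2\dd t\lesssim T^{-\frac1{15}}.
\]
The constants depend only on $p$, $H_0$ and the constants in \eqref{eq:K}, and not on $\nu$.

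\smallskip\noindent{\rm(iii)} For hard spheres, if also $F_{in}-\mu\in L^1(\RR^6)$, then for $T\ge2$
\[
\frac1T\int_0^T\iint h^2\mu\dd x\dd v\dd t\le C\,T^{-\frac1{30}},\qquad \frac1T\int_0^T\cH\dd t\le\frac C{\log T},
\]
where $C$ depends only on the kernel, $\nu$, $H_0$ and $\norm{F_{in}-\mu}_{L^1}$.
\end{theorem}

\begin{remark}
Free transport conserves $\cH$, so (i) is an effect of collisions. The first bound in (ii) is small once $T$ exceeds both the Taylor time $\nu/k^2$ and the phase mixing time $1/k$. The exponents are not optimized, and are far from those of the perturbative theory. At fixed $\nu$ we do not prove that $H(F(t))\to0$, because we cannot exclude that a vanishing amount of mass retains a fixed amount of entropy.
\end{remark}

For the weakly collisional limit we assume a true angular singularity,
\begin{equation}\label{eq:NC}
\theta^{2+2s}b(\cos\theta)\to b_0>0\qquad\text{as }\theta\to0,
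\end{equation}
and we introduce the symbol
\[
a(v,k)=c_sb_0\int|v-v_*|^\gamma\,|(v-v_*)\times k|^{2s}\mu_*\dd v_*,\qquad
c_s=4^{-s}\int_0^\infty\!\!\int_0^{2\pi}\frac{1-\cos(\vartheta\cos\phi)}{\vartheta^{1+2s}}\dd\phi\dd\vartheta .
\]

\begin{theorem}\label{thm:ED}
Assume \eqref{eq:K}, \eqref{eq:NC} and $H_0<\infty$. For each $\nu$ let $F^\nu$ be a weak solution with datum $F_{in}$, and set
\[
F^\nu_{app}(t)=\exp\Big(-tv\cdot\nabla_x-\frac{\nu t^{1+2s}}{1+2s}\,a(v,-i\nabla_x)\Big)F_{in}.
\]
Then
\[
\lim_{\nu\to0}\ \sup_{t\ge0}\Big(\big\|\sqrt{F^\nu(t)}-\sqrt{F^\nu_{app}(t)}\big\|_{L^2_{x,v}}+\big|H(F^\nu(t))-H(F^\nu_{app}(t))\big|\Big)=0.
\]
Moreover $H(F^\nu_{app}(t))=\sh(\nu^{\frac1{1+2s}}t)$, where $\sh$ is continuous, nonincreasing and independent of $\nu$, with $\sh(0)=H_0$ and $\sh(\infty)=0$.
\end{theorem}

\begin{remark}
In the limit, no entropy is lost for $t\ll\nu^{-1/(1+2s)}$ and none is left for $t\gg\nu^{-1/(1+2s)}$. The time-scale of \cite{BCD} is therefore exact, and it holds for every datum of finite entropy. The damping factor is the analogue for long-range interactions of the law $\exp(-c\nu k^2t^3)$ of Su and Oberman \cite{SO}.
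\end{remark}

\section{Outline of the proof}

All estimates are proved for integrable $b$, with constants that depend on $b$ only through \eqref{eq:K}. They therefore hold uniformly for the kernels $b_n$. We return to singular kernels at the end of the proofs of the two theorems.

\subsection{Long-time behavior}
The only information available is \eqref{eq:ren}. Its main consequence is Lemma \ref{lem:ren}, which bounds the renormalized collision term by the entropy dissipation. The bound is pointwise in $(t,x)$, uniform in the cutoff, and summable over all of $\RR^3_x$. It builds on the cancellation lemma of \cite{ADVW}, the decomposition of \cite{AV}, and the treatment of conservation defects in \cite{GSR09,Arsenio}. We then split frequencies, in the spirit of \cite{Schonbek}.

\smallskip\noindent$\diamond$ \textbf{Phase mixing.} The total dissipation is finite, so on average the solution is nearly collisionless. Velocity averages then decay by the mechanism of the averaging lemma \cite{GLPS}. No closeness to equilibrium is needed for this step.

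\begin{proposition}\label{prop:mix}
Let $\beta\in C^2$ have $\beta(1)=0$ and compactly supported derivative, and let $p$ be a polynomial. For every time interval $I$ and every $r>0$,
\[
\frac1{|I|}\int_I\norm{[\beta(G)p]_{>r}}_{L^2_x}^2\dd t\lesssim\Big(\frac\eta r\Big)^{1/7},\qquad \eta:=\frac1{|I|}+\Big(\frac\nu{|I|}\Big)^{1/2}.
\]
\end{proposition}

\noindent$\diamond$ \textbf{Taylor dispersion.} At low frequencies we use thirteen moments, following Kawashima \cite{Kaw}. Let $p_1,\dots,p_{13}$ be an $L^2(\mu)$-orthonormal basis of $W={\rm span}\{1,v_i,v_iv_l,|v|^2v_i\}$ such that $p_1,\dots,p_5$ span the collision invariants. Put $Y=([hp_j])_{j\le13}$ and $U=([hp_j])_{j\le5}$. These truncated moments are not conserved, but the defects are small at low frequencies.

\begin{proposition}\label{prop:low}
Let $\nu=1$, $0<r\le1$ and $t\ge2t_0>0$. Then
\[
\norm{U(t)_{\le r}}_{L^2_x}\lesssim\norm{e^{-ct|\xi|^2}\hat Y(0)}_{L^2_\xi}+r^{1/6}+\Big(\frac{t_0}t\Big)^{1/2}+\Big(\int_{t_0}^tD\Big)^{1/2}.
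\]
Under the assumptions of Theorem \ref{thm:decay}{\rm(iii)}, $\norm{U(t)_{\le r}}_{L^2_x}\lesssim r^{1/6}$ for all $t\ge0$.
\end{proposition}

\subsection{Weakly collisional limit}
Let $\eps=\nu^{1/(1+2s)}$, and let $\nu\to0$ along a sequence. In the next two propositions $F^\nu$ is a weak solution for the kernel $b_n$, where $n=n(\nu)\ge\eps^{-5}$. We follow the free flow by setting
\[
f^\nu(\tau,z,v)=G^\nu(\tau/\eps,\,z+\tau v/\eps,\,v),\qquad
f(\tau)=\exp\Big(-\frac{\tau^{1+2s}}{1+2s}a(v,-i\nabla_z)\Big)\frac{F_{in}}\mu,
\]
and $\sh(\tau)=H(\mu f(\tau))$. A deflection by an angle of order $\eps$ moves $z$ by a distance of order one. Dispersion forces the collision partner to be distributed according to $\mu$. This leads to a linear equation in the limit.

\begin{proposition}\label{prop:weak}
If $\tau_\nu\to\tau_*<\infty$, then $f^\nu(\tau_\nu)\rightharpoonup f(\tau_*)$ weakly in $L^1_{loc}(\RR^6)$.
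\end{proposition}

There is no evident compactness in $z$. We obtain strong convergence from a lower bound on the dissipation, as is done for gradient flows in \cite{SS}.

\begin{proposition}\label{prop:diss}
For every $\tau_0>0$ we have $\liminf_{\nu\to0}\nu\int_0^{\tau_0/\eps}D\dd t\ge H_0-\sh(\tau_0)$.
\end{proposition}

\subsection{Notation}
We write $\zeta=v-v_*$ and $\dd\pi=B\mu\mu_*\dd\sigma\dd v_*\dd v$. This measure is invariant under the exchange of primed and unprimed variables, and under the exchange of starred and unstarred variables. We set $\Delta\varphi=\varphi'+\varphi_*'-\varphi-\varphi_*$ and
\begin{gather*}
g=\sqrt G-1,\qquad q=\sqrt{G'G_*'}-\sqrt{GG_*},\qquad \se=[\Phi(G)],\\
\kappa=\tfrac1{10}\min\{1,3+\gamma\},\qquad \te=\se+\se^{1-\kappa},\qquad \sE=\sd+\sqrt{\sd\,\te}.
\end{gather*}
Then $g^2\le\Phi(G)$, $\int q^2\dd\pi\le\sd$ and $\norm{\se(t)}_{L^1_x}\le H_0$. The orthogonal projection of $L^2(\mu)$ onto the collision invariants is $\bP$. The smooth cutoff $\chi_R(v)=\chi(v/R)$ equals $1$ for $|v|\le R$ and $0$ for $|v|\ge2R$. Implicit constants may depend on $H_0$ and on fixed functions such as $\beta$ and $p$. We abbreviate $\cQ=\cQ(F,F)$.

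\section{Preliminaries}

The collision estimates of this section hold at almost every $(t,x)$, where $\se$ and $\sd$ are finite.

\subsection{Entropy bounds}
For $K\ge4$ we have
\begin{equation}\label{eq:large}
G\one_{G\ge K}\lesssim\Phi(G)/\log K.
\end{equation}
On the set $\mathfrak L=\{v:G>4e^{|v|^2/36}\}$ we have $\log G\gtrsim\jap v^2$. Using this on $\mathfrak L$, and H\"older's inequality on its complement, we get
\begin{equation}\label{eq:ent}
[\jap v^2G\one_{\mathfrak L}]\lesssim\se,\qquad [\jap v^2g^2]\lesssim\te.
\end{equation}
For $N\le1$ let $A_N=\{N/2<|\xi|\le N\}$. The Hausdorff--Young inequality gives $\norm{\hat u}_{L^2(A_N)}\lesssim N^{6/5}\norm u_{L^m}$ for $1\le m\le10/9$. Hence
\begin{equation}\label{eq:HY}
\norm{\hat u}_{L^2(A_N)}\lesssim N^{6/5}\ \text{ if }|u|\le\te,\qquad
\norm{\hat u}_{L^2(A_N)}\lesssim N^{6/5}(D+\sqrt D)\ \text{ if }|u|\le\sE.
\end{equation}

\subsection{The renormalized collision operator}

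\begin{lemma}\label{lem:canc}
If $|\alpha(v)|\lesssim\min\{1,|g(v)|\}$, then $\big|\int G_*(\alpha'-\alpha)\dd\pi\big|\lesssim\se$.
\end{lemma}

\begin{proof}
Since $\int(\alpha'-\alpha)\dd\pi=0$, we may replace $G_*$ by $G_*-1$ and apply Lemma \ref{lem:kernel}. Outside $\mathfrak L$ we have $|G-1|\lesssim|g|\mu^{-1/36}$. The pointwise bound on $\cK$ and Schur's test show that this part contributes $O([g^2])$. By the $L^1$ bound on $\cK$, the set $\mathfrak L$ contributes $O([\jap v^2G\one_{\mathfrak L}])$.
\end{proof}

Let $\dot\beta$ have compact support in $[0,K]$, and let $\varphi$ be bounded. Then $|G'G_*'-GG_*|\one_{G\le K}\lesssim KG_*+q^2$ is $\pi$-integrable. With $\Xi=\dot\beta(G)\varphi$ we may therefore symmetrize:
\begin{equation}\label{eq:sym}
\int\dot\beta(G)\cQ\,\varphi\dd v=\int(G'G_*'-GG_*)\,\Xi\dd\pi=-\frac12\int(G'G_*'-GG_*)(\Xi'-\Xi)\dd\pi.
\end{equation}
Put $\Gamma(y,y')=\beta(y)+\dot\beta(y)(y'-y)-\beta(y')$ and $\alpha=(G\dot\beta(G)-\beta(G))\varphi$. Expanding the middle expression in \eqref{eq:sym} gives
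\begin{equation}\label{eq:AV}
\int\dot\beta(G)\cQ\,\varphi\dd v=\int G_*\beta(G)(\varphi'-\varphi)\dd\pi+\int G_*(\alpha'-\alpha)\dd\pi+\int G_*'\Gamma(G,G')\varphi\dd\pi.
\end{equation}

\begin{lemma}\label{lem:J}
Let $\dot\beta$ be Lipschitz and compactly supported, with $0\le\dot\beta\le1$ and $0\le-y\ddot\beta(y)\le\delta\le1$. Then $\Gamma\ge0$, and $J=\int G_*'\Gamma(G,G')\dd\pi$ satisfies
\[
\int_{G\le G'}GG_*\big(\dot\beta(G)-\dot\beta(G')\big)^2\dd\pi\le2\delta J,\qquad J\le\frac{C\sd}{\log(2/\delta)}+C_\beta\,\se,
\]
where $C$ does not depend on $\beta$.
\end{lemma}

\begin{proof}
By symmetry $J=\int G_*\Gamma(G',G)\dd\pi$. For $u\ge G$ we have $u-G\ge G\log(u/G)\ge G(\dot\beta(G)-\dot\beta(u))/\delta$. So for $G\le G'$,
\[
\Gamma(G',G)=\int_G^{G'}(u-G)(-\ddot\beta(u))\dd u\ge\frac G{2\delta}\big(\dot\beta(G)-\dot\beta(G')\big)^2.
\]
This proves the first bound. Next take $\varphi=1$ in \eqref{eq:sym} and \eqref{eq:AV}. This shows that $J$ is finite. Lemma \ref{lem:canc}, applied to $\alpha$ minus its value at $G=1$, gives
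\[
J\le C_\beta\se+\int_{G\le G'}|G'G_*'-GG_*|\big(\dot\beta(G)-\dot\beta(G')\big)\dd\pi.
\]
Let $\Lambda=2\delta^{-1/2}$. If the ratio of $G'G_*'$ to $GG_*$ lies outside $[1/\Lambda,\Lambda]$, their difference is at most $j(G'G_*',GG_*)/\log\Lambda$. Otherwise it is at most $2|q|\sqrt{\Lambda GG_*}$. Hence
\[
J\le C_\beta\se+\frac{4\sd}{\log\Lambda}+2\sqrt{2\Lambda\delta\,\sd\,J},
\]
and Young's inequality finishes the proof.
\end{proof}

Define
\[
\cN(\varphi)=-\int q\,(\varphi'-\varphi)\dd\pi=-\frac12\int q\,\Delta\varphi\dd\pi.
\]
This vanishes on collision invariants. By the Cauchy--Schwarz inequality, for $\varphi\in W^{1,\infty}$ and polynomials $p$,
\begin{equation}\label{eq:N}
|\cN(\varphi)|\lesssim\norm\varphi_{W^{1,\infty}}\sqrt\sd,\qquad |\cN(p)|\lesssim\sqrt\sd,\qquad |\cN((1-\chi_R)p)|\lesssim e^{-cR^2}\sqrt\sd.
\end{equation}

\begin{lemma}\label{lem:ren}
Let $\beta\in C^2$ have compactly supported derivative. Then
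\begin{equation}\label{eq:main}
\Big|\int\dot\beta(G)\cQ\,\varphi\dd v-\dot\beta(1)\cN(\varphi)\Big|\lesssim\norm\varphi_{W^{1,\infty}}\,\sE.
\end{equation}
If $b$ is bounded, $\norm\varphi_{L^\infty}$ can replace $\norm\varphi_{W^{1,\infty}}$. If $\dot\beta(1)=0$, then also
\begin{equation}\label{eq:main1}
\Big|\int\dot\beta(G)\cQ\,\varpi\dd v\Big|\lesssim\sd+\sqrt{\sd\,\se}.
\end{equation}
\end{lemma}

\begin{proof}
We use \eqref{eq:sym} and $G'G_*'-GG_*=q(q+2\sqrt{GG_*})$. By symmetry, the left side of \eqref{eq:main} is at most $\int_{G\le G'}|q|\,|T_1+T_2+T_3|\dd\pi$, where
\[
T_1=q(\Xi'-\Xi),\quad T_2=2\sqrt{GG_*}\big(\dot\beta(G')-\dot\beta(G)\big)\varphi',\quad T_3=2\big(\sqrt{GG_*}\,\dot\beta(G)-\dot\beta(1)\big)(\varphi'-\varphi).
\]
The term $T_1$ contributes $O(\norm\varphi_\infty\sd)$. If $\dot\beta$ is supported in $[0,K]$, its increments are controlled by those of $(1-y/K)_+$. Lemma \ref{lem:J} with $\delta=1$ then gives $\int_{G\le G'}T_2^2\dd\pi\lesssim\norm\varphi_\infty^2(\sd+\se)$.

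Next, $|T_3|\lesssim(|g|+|g_*|)|\varphi'-\varphi|$, and $\int b\min\{1,\theta^2|\zeta|^2\}\dd\sigma\lesssim\jap\zeta^{2s}$. Therefore
\[
\int T_3^2\dd\pi\lesssim\norm\varphi_{W^{1,\infty}}^2\iint g^2|\zeta|^\gamma\jap\zeta^{2s}\mu\mu_*\dd v_*\dd v\lesssim\norm\varphi_{W^{1,\infty}}^2\te
\]
by \eqref{eq:ent}. If $b$ is bounded, no derivative of $\varphi$ is needed here. This proves \eqref{eq:main}.

Now let $\dot\beta(1)=0$ and $\varphi=\varpi$. If $\gamma\ge0$, then $T_3=0$. If $\gamma<0$, then $|\varpi'-\varpi|\lesssim\theta\jap{v_*}$. Indeed, for $|v|\ge8\jap{v_*}$ the segment $[v,v']$ stays outside the ball of radius $|v|/5$, and otherwise $|\zeta|\lesssim\jap{v_*}$. Thus $T_3^2\lesssim\min\{1,g^2\}\,G_*\theta^2\jap{v_*}^2$. Splitting according to whether $v_*\in\mathfrak L$, we get $\int T_3^2\dd\pi\lesssim\se$.
\end{proof}

\subsection{Coercivity}
The following is a version of the relaxation estimate of \cite{GSR09}.

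\begin{lemma}\label{lem:coer}
If $p$ has polynomial growth and $\bP p=0$, then $|[hp]|\lesssim\sqrt\sd+\te$. Moreover
\begin{equation}\label{eq:coer}
[\varpi g^2]\lesssim|U|^2+\sd+\min\{[g^2]^{3/2},[g^2]\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\gamma_0=\min\{\gamma,0\}$ and $\varphi=(I-\bP)g$. The coercivity of the linearized operator \cite{Mouhot} states that
\[
[\varpi\varphi^2]\lesssim\iiint|\zeta|^{\gamma_0}\mu\mu_*(\Delta\varphi)^2\dd\sigma\dd v_*\dd v.
\]
By the symmetry $\sigma\mapsto-\sigma$ we may restrict to $\theta\le\pi/2$. The region $|\zeta|<\delta$ contributes $O(\delta^{3+\gamma_0}[\varpi\varphi^2])$, so we may remove it for a small fixed $\delta$. The remaining kernel is bounded, and is at most a multiple of $B$. Since $\Delta\varphi=\Delta g=q-g'g_*'+gg_*$, we obtain
\[
[\varpi|(I-\bP)g|^2]\lesssim\sd+[g^2]^2.
\]
Finally $|h-2g|\lesssim\min\{g^2,|g|\}\lesssim|g|^{2-2\kappa}$. So H\"older's inequality gives $|[(h-2g)p]|\lesssim[g^2]^{1-\kappa}$ for any $p$ of polynomial growth. Both claims follow, \eqref{eq:coer} being trivial when $[g^2]\ge1$.
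\end{proof}

\section{Decay estimates}

\subsection{Phase mixing}

\begin{proof}[Proof of Proposition \ref{prop:mix}]
Put $w=\beta(G)$, so that $|w|\lesssim\min\{1,|g|\}$. We may assume $r\ge4\eta$. First let $\psi(v)$ be supported in $|v|\le2R$, with $R\ge1$ and $\norm\psi_{W^{1,\infty}}\le1$. Let $K_N$ be the kernel of the smooth Littlewood--Paley projection to a dyadic frequency $N\ge r/2$. Set
\[
u=K_N*[w\psi],\qquad \lambda=(N/\eta)^{1/6}\ge1,\qquad \ell=\lambda/N\le|I|.
\]
Cut $I$ into intervals $[t_1,t_2]$ of length between $\ell$ and $2\ell$. For $t\in[t_1,t_2]$, test \eqref{eq:ren} on $[t_1,t]$ against $\psi(v)K_N(x-y-(t-t')v)$. As a function of $(t',y,v)$, this solves the free transport equation. By \eqref{eq:main} and \eqref{eq:N},
\[
|u(t)-u_0(t)|\lesssim\nu\int_{t_1}^{t_2}\tilde K*(\sqrt\sd+\sE)\dd t',\qquad u_0(t)=K_N*\big[w(t_1,\cdot-(t-t_1)v,v)\psi\big].
\]
Here $\tilde K(y)=\sup_{|y'|\le4\ell R}(|K_N|+\ell|\nabla K_N|)(y-y')$ satisfies $\norm{\tilde K}_{L^1}\lesssim R^3\lambda^4$. Since $\te\lesssim1+\se$, we have $\norm{\sqrt\sd+\sE}_{L^1+L^2}\lesssim D+\sqrt D$. The function $u(t)$ is bounded in $L^2\cap L^\infty$. Writing $\norm u_2^2=\int uu_0+\int u(u-u_0)$, we get
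\[
\norm{u(t)}_2^2\lesssim\norm{u_0(t)}_2^2+R^3\lambda^4\,\nu\int_{t_1}^{t_2}(D+\sqrt D)\dd t'.
\]
For fixed $\xi$, the Fourier transform of $u_0$ is a multiple of $\int e^{-i(t-t_1)\xi\cdot v}\hat w(t_1,\xi,v)\psi\mu\dd v$. Apply Plancherel's theorem in the component of $v$ along $\xi$, and Cauchy--Schwarz in the other two. This gives $\int_\RR\norm{u_0}_2^2\dd t\lesssim1/N$. The entropy inequality gives $\nu\int_I(D+\sqrt D)\lesssim\eta|I|$. Summing over the intervals,
\[
\frac1{|I|}\int_I\norm u_2^2\dd t\lesssim\frac1\lambda+R^3\lambda^5\frac\eta N\lesssim R^3\Big(\frac\eta N\Big)^{1/6}.
\]
Now sum over $N\ge r/2$, and apply the result to a multiple of $\chi_Rp$. Since $\norm{[w(1-\chi_R)p]}_2\lesssim e^{-cR^2}$, the left side in the proposition is at most $C(R^C(\eta/r)^{1/6}+e^{-cR^2})$. Take $R^2$ to be a large multiple of $\log(r/\eta)$.
\end{proof}

The proposition also applies to $h^2=\beta_1(G)^2$. As $[h^2]$ is bounded in $L^1_x$, we have $\norm{[h^2]_{\le r}}_2^2\lesssim r^3$. For $|I|\ge1$ we have $\eta\lesssim|I|^{-1/2}$, and the choice $r=\eta^{1/22}$ gives
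\begin{equation}\label{eq:L4}
\frac1{|I|}\int_I\norm{[h^2]}_2^2\dd t\lesssim\eta^{3/22}\lesssim|I|^{-1/15}.
\end{equation}

\subsection{Taylor dispersion}
We use the following result of \cite{UKS,SK}. Let $V=(V_1,V_2,V_3)$ be real symmetric matrices. Let $M(\xi)$ be real, symmetric and nonnegative, and either constant or quadratic in $\xi$. If for $\xi\ne0$ no eigenvector of $\xi\cdot V$ lies in $\ker M(\xi)$, then
\begin{equation}\label{eq:SK}
\big|e^{-t(i\xi\cdot V+M(\xi))}\big|\lesssim e^{-ct|\xi|^2},\qquad|\xi|\le1.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:low}]
On each dyadic shell $A_N$, $N\le r$, we truncate velocities at a radius $R$ with $R^2=C\log(2/N)$. We take $C$ so large that the factors $e^{-cR^2}$ below are $O(N^4)$.

\smallskip\noindent$\diamond$ \textbf{General kernels.}
Let $V_{jl}=[vp_jp_l]$, let $\Pi$ be the projection onto the last eight coordinates of $\mathbb C^{13}$, and let $\Lambda=i\xi\cdot V+\Pi$. If $\varphi$ is a collision invariant, then $(\xi\cdot v)\varphi\in W$, and this is not a multiple of $\varphi$ unless $\varphi=0$. Hence \eqref{eq:SK} holds for $\Lambda$. Duhamel's formula
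\[
e^{-t\Lambda}\Pi=e^{-t}\Pi-\int_0^te^{-(t-t')\Lambda}\,i\xi\cdot V\,e^{-t'}\Pi\dd t'
\]
then gives
\begin{equation}\label{eq:gain}
|e^{-t\Lambda}\Pi|\lesssim e^{-t}+|\xi|e^{-ct|\xi|^2}.
\end{equation}

Put $Y^R=([h\chi_Rp_j])_j$, so that $\norm{Y^R-Y}_2\lesssim N^4$. Test \eqref{eq:ren} against $\chi_Rp_j$, use \eqref{eq:main} and \eqref{eq:N}, and add $\Pi\hat Y^R$ to both sides. On $A_N$ we obtain
\begin{equation}\label{eq:13}
\partial_t\hat Y^R+\Lambda\hat Y^R=\Pi\hat S+\hat S_1+\hat S_2,\qquad S_j=\cN(p_j)+Y_j-\nabla_x\cdot[h\,(vp_j)^\perp]\quad(j>5).
\end{equation}
Here $\perp$ denotes the component orthogonal to $W$. There is no term $S_j$ for $j\le5$, since then $\cN(p_j)=0$ and $vp_j\in W^3$. The term $S_1$ collects the truncation errors, and $S_2$ is the error in \eqref{eq:main}. They satisfy
\begin{equation}\label{eq:S12}
\norm{\hat S_1}_{L^2(A_N)}\lesssim N^4(1+\sqrt D),\qquad\norm{\hat S_2}_{L^2(A_N)}\lesssim R^CN^{6/5}(D+\sqrt D),
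\end{equation}
where we used \eqref{eq:HY}. By Lemma \ref{lem:coer} and \eqref{eq:HY} we can write $S=S_a+S_b$, independently of $N$, with
\[
\norm{\hat S_a}_{L^2(|\xi|\le1)}\lesssim\sqrt D,\qquad\norm{\hat S_b}_{L^2(A_N)}\lesssim N^{6/5}.
\]

Apply Duhamel's formula in $L^2(A_N)$, and recall that $\int_0^\infty D\le H_0$. By \eqref{eq:SK}, the terms $S_1$ and $S_2$ contribute
\[
O\big(N^2+R^CN^{6/5}(1+N^{-1})\big)=O(N^{1/6}).
\]
By \eqref{eq:gain}, $S_b$ contributes $O(N^{-1}N^{6/5})$. These bounds sum over the shells to $O(r^{1/6})$.

We estimate the contribution of $S_a$ on the whole ball $|\xi|\le r$ at once. The right side of \eqref{eq:gain} is bounded in $L^2_t$, uniformly in $\xi$. So the times $t'\in[t_0,t]$ contribute $O((\int_{t_0}^tD)^{1/2})$. The same right side is $O(t^{-1/2})$. So the times $t'\le t_0$ contribute $O(t^{-1/2}\int_0^{t_0}\sqrt D)=O((t_0/t)^{1/2})$. This proves the first claim.

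\smallskip\noindent$\diamond$ \textbf{Hard spheres.}
We remove $S_a$ at leading order by a Chapman--Enskog correction. Let $L$ be the linearized operator, defined by $[\psi L\varphi]=\frac14\int\Delta\varphi\Delta\psi\dd\pi$. For $j\le5$ let $X_j=(I-\bP)(vp_j)$, and let $\tilde X_j$ solve $L\tilde X_j=X_j$, $\bP\tilde X_j=0$. For hard spheres $\tilde X_j$ has polynomial growth \cite{GSR05}. Since $q=\Delta g+g'g_*'-gg_*$,
\[
\cN(\tilde X_j)=-2[gX_j]+\int gg_*\Delta\tilde X_j\dd\pi=-[hX_j]+O(\te).
\]
Define $Z_j=[\hat h\chi_R(p_j-i\xi\cdot\tilde X_j)]$, and test \eqref{eq:ren} against $\chi_Rp_j$ and $\chi_R\tilde X_j$. This is allowed because $b$ is bounded. The term $i\xi\cdot[\hat hX_j]$ in the flux of $U_j$ cancels against the contribution of $\cN(\tilde X_j)$. Lemma \ref{lem:coer} applies to $\tilde X_j$ and to $(I-\bP)(v\otimes\tilde X_j)$. It lets us express the second-order term through $\hat U$, and then replace $\hat U$ by $Z$. We get
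\[
\partial_tZ+(i\xi\cdot V+M(\xi))Z=\hat S_0+\hat S_1+\hat S_2,\qquad M_{jl}(\xi)=[(\xi\cdot X_l)(\xi\cdot\tilde X_j)],
\]
where now $j,l\le5$. The terms $S_1,S_2$ satisfy \eqref{eq:S12}, and
\[
\norm{\hat S_0}_{L^2(A_N)}\lesssim N^2\sqrt D+N\cdot N^{6/5}.
\]
The matrix $M$ is symmetric and nonnegative. Its kernel consists of the invariants $\varphi$ for which $(\xi\cdot v)\varphi$ is an invariant. So \eqref{eq:SK} holds as before, and the sources contribute $O(N^{1/6})$.

We also have $\norm{Z-\hat U}_{L^2(A_N)}\lesssim N$ at all times. Finally $|U(0)|\lesssim[|h(0)|]^{1-\kappa}$ and $[|h(0)|]\in L^1_x$, so $\norm{\hat U(0)}_{L^2(A_N)}\lesssim N^{6/5}$. Summing over the shells proves the second claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm:decay}}
For integrable $b$, part (ii) follows from Proposition \ref{prop:mix} and \eqref{eq:L4}. The bounds pass to limits $F_n\to F$ by almost everywhere convergence and weak lower semicontinuity. For the other two parts we replace $F$ by $F(t/\nu,x/\nu,v)$, and so assume $\nu=1$.

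\smallskip\noindent$\diamond$ \textbf{Part (i).}
Let $b$ be integrable, and let $K\ge4$. By \eqref{eq:large},
\begin{equation}\label{eq:gh}
[g^2]\lesssim K[h^2]+\se/\log K.
\end{equation}
Also $\int[h^2]^{3/2}\dd x\lesssim\norm{[h^2]}_2$, by the Cauchy--Schwarz inequality and the $L^1$ bound. Thus \eqref{eq:coer} yields
\begin{equation}\label{eq:H1}
\cH\lesssim\norm U_2^2+D+K^{3/2}\norm{[h^2]}_2+1/\log K.
\end{equation}

We next show that $\cH$ varies slowly. Choose $\beta_K\in C^2$ equal to $(y-1)^2/(y+1)$ on $[0,K]$, constant for large $y$, and lying between $0$ and $(y-1)^2/(y+1)$. Then
\[
\beta_K(G)\lesssim g^2\lesssim\beta_K(G)+\Phi(G)/\log K,
\]
with constants independent of $K$. Test the equation for $\beta_K(G)$ against $\varpi(v)\chi(x/\rho)$. By \eqref{eq:ent} the transport term is $O(\rho^{-1+3\kappa})$, and it vanishes as $\rho\to\infty$. So \eqref{eq:main1} gives, for $t'<t$,
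\begin{equation}\label{eq:H2}
\cH(t)\lesssim\cH(t')+1/\log K+C_K\int_{t'}^t(D+\sqrt D).
\end{equation}

Let $\ell\ge1$, $t\ge2t_0+\ell$ and $\delta=\int_{t_0}^tD$. Average \eqref{eq:H2} over $t'\in[t-\ell,t]$ and insert \eqref{eq:H1}. Propositions \ref{prop:mix} and \ref{prop:low} and the bound \eqref{eq:L4} give, for $r\le1$,
\begin{align*}
\cH(t)\lesssim{}&\norm{e^{-c(t-\ell)|\xi|^2}\hat Y(0)}_2^2+\frac{t_0}{t-\ell}+C_K(\delta+\sqrt{\ell\delta})\\
&+(r\sqrt\ell)^{-1/7}+K^{3/2}\ell^{-1/30}+r^{1/3}+\frac1{\log K}.
\end{align*}
Let $t\to\infty$, then $t_0\to\infty$, then $\ell\to\infty$, and finally $K\to\infty$ and $r\to0$. This proves (i) for integrable $b$.

If $F$ is a limit of solutions $F_n$, we may assume that $D_n\dd t$ converges vaguely to a finite measure $\mathfrak d$ on $[0,\infty)$. The functional $\cH$ is convex in $F$, hence weakly lower semicontinuous. So the last inequality holds for $F$ with $\delta=\mathfrak d([t_0,\infty))$, and we conclude in the same way.

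\smallskip\noindent$\diamond$ \textbf{Part (iii).}
Here $\varpi=1$. By \eqref{eq:coer} there is $\delta_0>0$ such that $[h^2]\lesssim[g^2]\lesssim|U|^2+\sd$ wherever $[g^2]\le\delta_0$. The remaining set of $x$ has measure at most $H_0/\delta_0$. Therefore
\[
\int[h^2]\dd x\lesssim\norm U_2^2+D+\norm{[h^2]}_2 .
\]
By Propositions \ref{prop:mix} and \ref{prop:low} and \eqref{eq:L4}, for $T\ge1$ the average of the right side over $[0,T]$ is
\[
O\big(r^{1/3}+(r\sqrt T)^{-1/7}+T^{-1/30}\big).
\]
Take $r=T^{-1/10}$. The bound on $\cH$ follows from \eqref{eq:gh} with $K=4T^{1/60}$. For $T\le1$ both averages are bounded by a multiple of $H_0$.\qed

\section{Enhanced dissipation}

\subsection{The limit equation}
Write $\sigma=\cos\theta\,\zeta/|\zeta|+\sin\theta\,\omega$, where $\omega$ belongs to the unit circle of $\zeta^\perp$. Put $\theta=\eps\vartheta$ and $t=\tau/\eps$, so that $\nu\dd t=\eps^{2s}\dd\tau$. By \eqref{eq:NC} and $n\ge\eps^{-5}$,
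\begin{equation}\label{eq:scal}
\eps^{2s}b_n\dd\sigma=b^\eps(\vartheta)\dd\omega\dd\vartheta,\qquad b^\eps\lesssim\vartheta^{-1-2s},\qquad b^\eps\to b_0\vartheta^{-1-2s},
\end{equation}
and $t(v'-v)\to y:=\frac12\tau|\zeta|\vartheta\omega$. Both limits are locally uniform for $\vartheta>0$. Define $\cL$ by
\[
\tau^{2s}\cL\psi(z,v)=b_0\int\!\!\int_0^\infty\!\!\int\big(\psi(z-y,v)-\psi(z,v)\big)\dd\omega\,\frac{\dd\vartheta}{\vartheta^{1+2s}}\,|\zeta|^\gamma\mu_*\dd v_*.
\]
The symbol of $\cL$ in $z$ is $-a(v,k)$, so $\partial_\tau f=\tau^{2s}\cL f$.

For fixed $v$, the operator $\cL$ generates a symmetric stable process whose jump density is comparable to $|y|^{-3-2s}$. Thus for $\tau>0$ the function $f(\tau)$ is the convolution of $f(0)$ with a smooth positive probability density. For almost every $v$ we have $f(0)-1\in L^1_z+L^2_z$. Hence $f(\tau)-1$ lies in every Sobolev space $H^m_z$, and $f$ is bounded below, locally uniformly in $\tau>0$. We may therefore differentiate $\int\Phi(f)\dd z$ in $\tau$.

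As $\tau\to0$ this integral tends to its initial value, by Jensen's inequality and lower semicontinuity. As $\tau\to\infty$ it tends to $0$, because $\Phi(f)\le(f-1)^2$. Integrating in $v$, we find that $\sh$ has the properties stated in Theorem \ref{thm:ED}, and that
\begin{equation}\label{eq:limH}
H_0-\sh(\tau_0)=\frac12\int_{\tau\le\tau_0}j\big(f(\tau,z-y,v),f(\tau,z,v)\big)\dd\lambda,
\end{equation}
where $\dd\lambda=b_0|\zeta|^\gamma\mu\mu_*\vartheta^{-1-2s}\dd\omega\dd\vartheta\dd v_*\dd v\dd z\dd\tau$.

\begin{proof}[Proof of Proposition \ref{prop:weak}]
Fix $K\ge4$. Let $\beta(u)=u$ for $u\le K$, and $\dot\beta(u)=(1-K^{-1}\log(u/K))_+$ for $u\ge K$. By \eqref{eq:large},
\begin{equation}\label{eq:betaK}
\norm{f^\nu(\tau)-\beta(f^\nu(\tau))}_{L^1(\mu\dd z\dd v)}\lesssim1/\log K.
\end{equation}
For $\psi\in C_c^\infty([0,\infty)\times\RR^6)$, test \eqref{eq:ren} against $\varphi=\psi(\eps t,x-tv,v)$. This gives
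\begin{equation}\label{eq:weak}
\int[\beta(f^\nu)\psi]\dd z\,\Big|_0^{\tau_\nu}-\int_0^{\tau_\nu}\!\!\int[\beta(f^\nu)\partial_\tau\psi]\dd z\dd\tau=\eps^{2s}\int_0^{\tau_\nu}\!\!\int(I_1+I_2+I_3)\dd x\dd\tau,
\end{equation}
where $I_1,I_2,I_3$ are the three terms in \eqref{eq:AV}. The function $\alpha$ vanishes where $G\le K$. So Lemma \ref{lem:canc} gives $|I_2|\le C_K\se$. Lemma \ref{lem:J} with $\delta=1/K$ gives $|I_3|\lesssim\sd/\log K+C_K\se$. These two terms contribute $O(1/\log K)+O_K(\eps^{2s})$ to \eqref{eq:weak}. In $I_1$ we write $G_*=1+(G_*-1)$.

\smallskip\noindent$\diamond$ \textbf{Collisions with the background.}
In the variables $(\tau,z,v)$ we have $\varphi'-\varphi=\psi(\tau,z-t(v'-v),v')-\psi(\tau,z,v)$. The displacement $(t(v'-v),v'-v)$ is $O(|\zeta|\vartheta)$, and its average over $\omega$ is $O(|\zeta|\vartheta^2)$. By Taylor's formula,
\begin{equation}\label{eq:dom}
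\Big\|\int(\varphi'-\varphi)\dd\omega\Big\|_{L^1_z}\lesssim\min\{1,\jap\zeta^2\vartheta^2\}.
\end{equation}
By \eqref{eq:scal} and dominated convergence, $\eps^{2s}\iint B\mu_*(\varphi'-\varphi)\dd\sigma\dd v_*$ converges to $\tau^{2s}\cL\psi$ in $L^1(\mu\dd\tau\dd z\dd v)$ on bounded intervals of $\tau$. So this part of $I_1$ contributes
\[
\int_0^{\tau_\nu}\!\!\int[\beta(f^\nu)\,\tau^{2s}\cL\psi]\dd z\dd\tau+o(1).
\]

\smallskip\noindent$\diamond$ \textbf{Collisions with the perturbation.}
Let
\[
\Omega(t,x,v_*)=\int\mu\,\Big|\int B\,(\varphi'-\varphi)\dd\sigma\Big|\dd v.
\]
For any $\varrho\in(0,1)$ we have $|G_*-1|\le\varrho+2\varrho^{-1}g_*^2$. The rest of $I_1$ is therefore at most $C_K\int(\varrho+\varrho^{-1}g_*^2)\Omega\mu_*\dd v_*$. By \eqref{eq:dom}, the first term contributes $O_K(\varrho)$ to \eqref{eq:weak}.

For the second term we use dispersion. The function $\varphi(t,x,\cdot)$ vanishes unless $|x|\lesssim\jap t$. Its derivatives of order $m$ are $O(\jap t^m)$. It is supported in a ball $S$ of radius $O(1/\jap t)$ with bounded center, which we enlarge by $1/\jap t$. Where $\theta|\zeta|\le1/\jap t$, we use Taylor's formula after averaging in $\omega$. Elsewhere we bound $\varphi$ and $\varphi'$ separately, and for $\varphi'$ we change variables $v\mapsto v'$ as in Lemma \ref{lem:kernel}. With $c_0=3+\min\{\gamma,0\}$, this gives
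\[
\Omega\lesssim\int_S|\zeta|^\gamma(1+\jap t|\zeta|)^{2s}\dd v\lesssim\jap t^{2s-c_0}\jap{v_*}^2.
\]
By \eqref{eq:ent} and $t\lesssim1/\eps$,
\[
\eps^{2s}\iint g_*^2\,\Omega\mu_*\dd v_*\dd x\lesssim\eps^{2s}\jap t^{2s-c_0}\int_{|x|\lesssim\jap t}\te\dd x\lesssim\eps^{2s}\jap t^{2s-c_0+3\kappa}\lesssim\eps^{\min\{2s,\,c_0-3\kappa\}}\to0.
\]

\smallskip\noindent$\diamond$ \textbf{Passage to the limit.}
By the entropy bound, along a subsequence $f^\nu\rightharpoonup\bar f$ and $f^\nu(\tau_\nu)\rightharpoonup f_*$ weakly in $L^1_{loc}$. In \eqref{eq:weak} let $\nu\to0$, then $\varrho\to0$, then $K\to\infty$. Using \eqref{eq:betaK}, we get
\[
\int[f_*\psi(\tau_*)]\dd z-\int[f(0)\psi(0)]\dd z=\int_0^{\tau_*}\!\!\int[\bar f\,(\partial_\tau+\tau^{2s}\cL)\psi]\dd z\dd\tau.
\]
For almost every $v$, this says that $\bar f-1\in L^1_\tau(L^1_z+L^2_z)$ solves a fractional heat equation with coefficients independent of $z$. By density we may test against smooth solutions of the backward equation. This shows that $\bar f=f$ on $[0,\tau_*]$ and $f_*=f(\tau_*)$.
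\end{proof}

\subsection{Entropy dissipation}

\begin{proof}[Proof of Proposition \ref{prop:diss}]
For large $\Lambda$, let $\cU$ be the set of collisions with
\[
\Lambda^{-1}\le\tau\le\tau_0,\qquad|z|,|v|,|v_*|\le\Lambda,\qquad|\zeta|\ge\Lambda^{-1},\qquad\Lambda^{-1}\le\vartheta\le\Lambda,
\]
where $z=x-tv$. Exchanging the two particles maps $\cU$ to a set on which $|x-tv_*|\le\Lambda$. On the intersection of the two sets we would have $t|\zeta|\le2\Lambda$, so they are disjoint for small $\eps$. By \eqref{eq:scal},
\[
\nu\int_0^{\tau_0/\eps}D\dd t\ge\Big(\frac12-o(1)\Big)\int_\cU j(G'G_*',GG_*)\dd\lambda.
\]
We identify the limits of the four factors on $\cU$.

By Proposition \ref{prop:weak}, $G\rightharpoonup f(\tau,z,v)$ weakly in $L^1(\cU)$. For $G'$ we pass to the post-collisional variables $(v',v_*',\omega')$ and $z'=x-tv'$. This change preserves $\dd\pi\dd x$ and $\vartheta$, and $G'=f^\nu(\tau,z',v')$. Uniformly on $\cU$ we have $(v',v_*',\omega',z')\to(v,v_*,-\omega,z-y)$. So $G'$ is equi-integrable. Testing against continuous functions shows that $G'\rightharpoonup f(\tau,z-y,v)$ weakly in $L^1(\cU)$.

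For fixed $x$, the velocities $v$ with $|x-tv|\le\Lambda$ form a set of measure $O(t^{-3})$. Hence $\int_\cU g_*^2\dd\lambda\lesssim_\Lambda\eps^3$. The same change of variables gives the same bound for $g_*'$.

By Egorov's theorem, along a subsequence $G_*$ and $G_*'$ tend to $1$ uniformly on a set $\cU'\subset\cU$ whose complement has arbitrarily small measure. On $\cU'$ the products $GG_*$ and $G'G_*'$ converge weakly in $L^1$ to $f(\tau,z,v)$ and $f(\tau,z-y,v)$. The function $j$ is nonnegative, convex and lower semicontinuous. Therefore
\[
\liminf\int_{\cU}j(G'G_*',GG_*)\dd\lambda\ge\int_{\cU'}j\big(f(\tau,z-y,v),f(\tau,z,v)\big)\dd\lambda.
\]
Let $\cU'$ exhaust $\cU$, let $\Lambda\to\infty$, and use \eqref{eq:limH}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ED}}
It suffices to consider sequences $\nu\to0$ and $t_\nu=\tau_\nu/\eps$ with $\tau_\nu\to\tau_*\in[0,\infty]$. First let $F^\nu$ solve the truncated equation with $n\ge\eps^{-5}$. Combine the entropy inequality with Proposition \ref{prop:diss} for each $\tau_0<\tau_*$, and use Proposition \ref{prop:weak}. We get
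\begin{equation}\label{eq:fin}
\limsup H(F^\nu(t_\nu))\le\sh(\tau_*),\qquad f^\nu(\tau_\nu)\rightharpoonup f(\tau_*).
\end{equation}
If $\tau_*=\infty$ we put $f(\infty)=1$, and the second statement follows from the first.

Now let $F^\nu$ be a weak solution for the singular kernel. Sets of bounded entropy are metrizable for weak $L^1_{loc}$ convergence, and $H$ is weakly lower semicontinuous. For each $\nu$ we can therefore pick an approximating solution, with $n\ge\eps^{-5}$, whose profile at time $t_\nu$ is within $\nu$ of $f^\nu(\tau_\nu)$ and whose entropy at that time is at least $H(F^\nu(t_\nu))-\nu$. So \eqref{eq:fin} holds for $F^\nu$ as well.

Lower semicontinuity now gives $H(F^\nu(t_\nu))\to\sh(\tau_*)$. Integrate the inequality
\[
\tfrac14\big(\sqrt{y_1}-\sqrt{y_2}\big)^2\le\Phi(y_1)+\Phi(y_2)-2\Phi\Big(\frac{y_1+y_2}2\Big)
\]
with $y_1=f^\nu(\tau_\nu)$ and $y_2=f(\tau_*)$, and use lower semicontinuity in the last term. We obtain $\sqrt{f^\nu(\tau_\nu)}-\sqrt{f(\tau_*)}\to0$ in $L^2(\mu\dd z\dd v)$. The same argument applies to $f(\tau_\nu)$. Since $F^\nu_{app}(t,x,v)=\mu f(\eps t,x-tv,v)$, the theorem follows.\qed

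\appendix
\section{A basic inequality}

The next lemma is a quantitative form of the cancellation lemma of \cite{ADVW}. The constants depend on $b$ only through \eqref{eq:K}.

\begin{lemma}\label{lem:kernel}
Let $b$ be integrable. There is a kernel $\cK$ such that, for bounded $\alpha$ and $[\jap v^2|u|]<\infty$,
\[
\int u_*(\alpha'-\alpha)\dd\pi=\iint\alpha(v)u(v_*)\cK(v,v_*)\dd v\dd v_* .
\]
It satisfies
\[
|\cK|\lesssim|\zeta|^\gamma(\mu\mu_*)^{5/9},\qquad\int|\cK|\dd v\lesssim\jap{v_*}^2\mu_*.
\]
\end{lemma}

\begin{proof}
Use polar coordinates centered at $v_*$. The vector $v'-v_*$ has length $|\zeta|\cos(\theta/2)$ and makes the angle $\theta/2$ with $\zeta$. Changing variables from $v$ to $v'$ at fixed $\theta$ in the term containing $\alpha'$ gives
\[
\cK=|\zeta|^\gamma\mu_*\int b\,\big(\cos^{-3-\gamma}(\theta/2)\,\mu(v+y)-\mu(v)\big)\dd\sigma,\qquad y=|\zeta|\tan(\theta/2)\,\omega,\quad\omega\perp\zeta.
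\]
After averaging over $\omega$, the bracket is $O(\theta^2\jap\zeta^2)$ times the supremum of $\mu+|\nabla^2\mu|$ over the disc of center $v$ and radius $|y|\le|\zeta|$ in the plane $v+\zeta^\perp$.

For the pointwise bound, let $v_\perp$ be the common component of $v$ and $v_*$ orthogonal to $\zeta$. Let $m^2$ be the sum of the squares of their components along $\zeta$. For $y\perp\zeta$ with $|y|\le|\zeta|\le\sqrt2\,m$, put $X=m^2+|v_\perp+y|^2$. Then $|v_\perp|^2\le3X$, and so
\[
|v+y|^2+|v_*|^2=X+|v_\perp|^2\ge\tfrac47(X+2|v_\perp|^2)\ge\tfrac47(|v|^2+|v_*|^2).
\]
Since $4/7>5/9$, the polynomial factors are absorbed.

For the $L^1$ bound, first let $\theta\le1/\jap\zeta$. Then $|y|\le1$, and these angles contribute $O(|\zeta|^\gamma\jap\zeta^{2s}\mu^{1/2}\mu_*)$ to $\cK$. For $\theta>1/\jap\zeta$ we estimate the two terms separately, undoing the change of variables in the first. Each has $v$-integral $O(\mu_*\int|\zeta|^\gamma\jap\zeta^{2s}\mu\dd v)$. The claim follows because $\gamma>-3$ and $\gamma+2s<2$.
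\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ADVW} R. Alexandre, L. Desvillettes, C. Villani and B. Wennberg, \emph{Entropy dissipation and long-range interactions}, Arch. Ration. Mech. Anal. 152 (2000).
\bibitem{AMUXY} R. Alexandre, Y. Morimoto, S. Ukai, C.-J. Xu and T. Yang, \emph{The Boltzmann equation without angular cutoff in the whole space: I}, J. Funct. Anal. 262 (2012).
\bibitem{AV} R. Alexandre and C. Villani, \emph{On the Boltzmann equation for long-range interactions}, Comm. Pure Appl. Math. 55 (2002).
\bibitem{Arsenio} D. Ars\'enio, \emph{From Boltzmann's equation to the incompressible Navier--Stokes--Fourier system with long-range interactions}, Arch. Ration. Mech. Anal. 206 (2012).
\bibitem{BGL} C. Bardos, F. Golse and C. D. Levermore, \emph{Fluid dynamic limits of kinetic equations II}, Comm. Pure Appl. Math. 46 (1993).
\bibitem{BCD} J. Bedrossian, M. Coti Zelati and M. Dolce, \emph{Taylor dispersion and phase mixing in the non-cutoff Boltzmann equation on the whole space}, arXiv (2022); Proc. Lond. Math. Soc. (2024).
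\bibitem{CLN} S. Chaturvedi, J. Luk and T. T. Nguyen, \emph{The Vlasov--Poisson--Landau system in the weakly collisional regime}, J. Amer. Math. Soc. 36 (2023).
\bibitem{Des} L. Desvillettes, \emph{Convergence to equilibrium in large time for Boltzmann and B.G.K. equations}, Arch. Ration. Mech. Anal. 110 (1990).
\bibitem{DV} L. Desvillettes and C. Villani, \emph{On the trend to global equilibrium for spatially inhomogeneous kinetic systems: the Boltzmann equation}, Invent. Math. 159 (2005).
\bibitem{DL} R. J. DiPerna and P.-L. Lions, \emph{On the Cauchy problem for Boltzmann equations: global existence and weak stability}, Ann. of Math. 130 (1989).
\bibitem{DHWY} R. Duan, F. Huang, Y. Wang and T. Yang, \emph{Global well-posedness of the Boltzmann equation with large amplitude initial data}, Arch. Ration. Mech. Anal. 225 (2017).
\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis, \emph{Regularity of the moments of the solution of a transport equation}, J. Funct. Anal. 76 (1988).
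\bibitem{GSR05} F. Golse and L. Saint-Raymond, \emph{Hydrodynamic limits for the Boltzmann equation}, Riv. Mat. Univ. Parma (7) 4** (2005).
\bibitem{GSR09} F. Golse and L. Saint-Raymond, \emph{The incompressible Navier--Stokes limit of the Boltzmann equation for hard cutoff potentials}, J. Math. Pures Appl. 91 (2009).
\bibitem{GS} P. T. Gressman and R. M. Strain, \emph{Global classical solutions of the Boltzmann equation without angular cut-off}, J. Amer. Math. Soc. 24 (2011).
\bibitem{HJKLP} L. He, J.-C. Jiang, J.-I. Kim, D. Lee and S. Park, \emph{A kinetic concentration criterion for large-data Boltzmann dynamics}, arXiv:2610.12093.
\bibitem{IS} C. Imbert and L. Silvestre, \emph{Global regularity estimates for the Boltzmann equation without cut-off}, J. Amer. Math. Soc. 35 (2022).
\bibitem{Kato} T. Kato, \emph{Strong $L^p$-solutions of the Navier--Stokes equation in $\RR^m$, with applications to weak solutions}, Math. Z. 187 (1984).
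\bibitem{Kaw} S. Kawashima, \emph{The Boltzmann equation and thirteen moments}, Japan J. Appl. Math. 7 (1990).
\bibitem{Lee} D. Lee, \emph{Constructive trend to equilibrium for low-regularity Boltzmann and BGK equations}, arXiv:2611.23902.
\bibitem{Leray} J. Leray, \emph{Sur le mouvement d'un liquide visqueux emplissant l'espace}, Acta Math. 63 (1934).
\bibitem{Lions} P.-L. Lions, \emph{Compactness in Boltzmann's equation via Fourier integral operators and applications I--III}, J. Math. Kyoto Univ. 34 (1994).
\bibitem{Mouhot} C. Mouhot, \emph{Explicit coercivity estimates for the linearized Boltzmann and Landau operators}, Comm. Partial Differential Equations 31 (2006).
\bibitem{SS} E. Sandier and S. Serfaty, \emph{Gamma-convergence of gradient flows with applications to Ginzburg--Landau}, Comm. Pure Appl. Math. 57 (2004).
\bibitem{Schonbek} M. E. Schonbek, \emph{$L^2$ decay for weak solutions of the Navier--Stokes equations}, Arch. Ration. Mech. Anal. 88 (1985).
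\bibitem{SK} Y. Shizuta and S. Kawashima, \emph{Systems of equations of hyperbolic-parabolic type with applications to the discrete Boltzmann equation}, Hokkaido Math. J. 14 (1985).
\bibitem{Strain} R. M. Strain, \emph{Optimal time decay of the non cut-off Boltzmann equation in the whole space}, Kinet. Relat. Models 5 (2012).
\bibitem{SO} C. H. Su and C. Oberman, \emph{Collisional damping of a plasma echo}, Phys. Rev. Lett. 20 (1968).
\bibitem{UKS} T. Umeda, S. Kawashima and Y. Shizuta, \emph{On the decay of solutions to the linearized equations of electro-magneto-fluid dynamics}, Japan J. Appl. Math. 1 (1984).
\bibitem{Wiegner} M. Wiegner, \emph{Decay results for weak solutions of the Navier--Stokes equations on $\RR^n$}, J. London Math. Soc. 35 (1987).
\end{thebibliography}

\end{document}
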